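\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\findemo}{\hfill $\Box$ \vspace{1.5ex}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RP}{\mathbb RP^2}
\newcommand{\CP}{\mathbb CP^2}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\conj}{conj}
\DeclareMathOperator{\im}{Im}

\begin{document}
\setlength{\parindent}{0mm}
\setlength{\parskip}{0.7ex}
\title{ELEVEN NESTS IN DEGREE $12$: A PSEUDOHOLOMORPHIC REAL SCHEME WHICH IS NOT ALGEBRAIC}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a nonsingular real pseudoholomorphic plane curve of degree $12$ whose real part is not isotopic in $\RP$ to the real part of any nonsingular real algebraic curve of degree $12$. This answers the real symplectic isotopy problem. The real part consists of eleven nests of depth $2$ lying outside each other. The curve is symmetric, but the algebraic prohibition assumes nothing about symmetry, type or complex orientations. In every degree $6k$ with $k\ge4$, we also give a real scheme which is realized by a symmetric dividing pseudoholomorphic curve and by no dividing algebraic curve.
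\end{abstract}
\tableofcontents

\section{Introduction and statements of results}

\subsection{Brief history}

The \textit{real scheme} of a nonsingular real plane curve is the isotopy type of its real part in $\RP$. Hilbert's 16th problem asks for the real schemes of algebraic curves of a given degree. The classical restrictions on these schemes also hold for the real pseudoholomorphic curves of Gromov \cite{Gro}. This leads to the \textit{real symplectic isotopy problem}: is some real scheme realized by a pseudoholomorphic curve, but by no algebraic curve of the same degree?

The two categories are known to differ once more data is recorded. Examples involving reducible curves or curves on ruled surfaces were found by Fiedler-Le Touz\'e, Orevkov, Shustin and Welschinger (see \cite{FO}, \cite{OS1}, \cite{OS2}, \cite{W}, and recently \cite{O2}). For nonsingular plane curves, one can require invariance under the involution $s:[x:y:z]\mapsto[x:-y:z]$. Such curves are called \textit{symmetric}. Orevkov and Shustin \cite{OS2} found a difference for symmetric $M$-curves of degree $8$, and Brugall\'e found one in degree $7$.

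\begin{thm}[Brugall\'e, \cite{Br}]\label{brugalle}
In degree $7$, each of the real schemes $\langle J\amalg 8\amalg 1\langle4\rangle\rangle$ and $\langle J\amalg 4\amalg 1\langle8\rangle\rangle$ is realized by a symmetric dividing pseudoholomorphic curve and by no symmetric dividing algebraic curve.
\end{thm}

Orevkov later obtained a result without symmetry, in which the additional datum is the complex orientation.

\begin{thm}[Orevkov, \cite{O1}]\label{orevkov}
In every degree congruent to $9$ modulo $12$, there is a nonsingular dividing pseudoholomorphic curve whose real part, equipped with its complex orientation, is not realized by a dividing algebraic curve of that degree.
\end{thm}

Neither theorem prohibits a real scheme as such. The problem itself is recorded as open in \cite{Br} and in \cite[\S2]{O1}, and we know of no later solution.

\subsection{Main results}

We use Viro's notation \cite{V1}. Let $N_k$ denote a nest of depth $k$, so that $N_1=1$ and $N_{k+1}=1\langle N_k\rangle$. For $k\ge2$, put
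$$S_k=\langle\, 9N_k\amalg 2N_2\,\rangle .$$
This scheme consists of nine nests of depth $k$ and two nests of depth $2$, all lying outside each other.

\begin{thm}\label{main1}
The real scheme
$$S_2=\langle\,\underbrace{1\langle1\rangle\amalg\dots\amalg1\langle1\rangle}_{11}\,\rangle$$
is realized by a nonsingular symmetric real pseudoholomorphic curve of degree $12$. It is not realized by any nonsingular real algebraic curve of degree $12$.
\end{thm}
\textit{Proof. }The curve is constructed in Proposition \ref{construction}. An algebraic realization would be dividing by Proposition \ref{typeI}. This is excluded by Lemma \ref{forced} and Proposition \ref{prohibition}.\findemo

Thus the hypotheses of symmetry and type in Theorem \ref{brugalle}, and the orientations in Theorem \ref{orevkov}, can all be dropped, at the price of working in degree $12$. We do not know whether $12$ is the smallest such degree. If only the type is retained, we get examples in infinitely many degrees.

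\begin{thm}\label{main2}
For every $k\ge4$, the real scheme $S_k$ is realized by a nonsingular symmetric dividing real pseudoholomorphic curve of degree $6k$. It is not realized by any nonsingular dividing real algebraic curve of degree $6k$.
\end{thm}
\textit{Proof. }Combine Proposition \ref{construction}, Lemma \ref{forced} and Proposition \ref{prohibition}.\findemo

\textbf{Remark. }Ten nests of depth $2$ are realized algebraically in degree $12$, by the curve $f^2=\varepsilon(x^2+y^2+z^2)^6$ where $f$ is a sextic with ten empty ovals.

\vspace{1ex}
Section \ref{prelim} contains the topological restrictions that we need. Section \ref{admissible} describes the deformations and the limits of certain dividing curves. The construction is carried out in section \ref{pseudo} and the prohibition in section \ref{algebraic}.

Several earlier ideas enter the proofs. The construction doubles two cubics of a pencil in a non-holomorphic way. It is a real variant of the braided tori of Fintushel and Stern \cite{FS}, and is related to the perturbation of a triple cubic in \cite{O1}. The use of cubics through nine points to distinguish the two categories was proposed in \cite{FO}. The prohibition is an extremal form of the Hilbert--Rohn--Gudkov method, which was applied to pseudoholomorphic questions in \cite{OS1} and \cite{OS2}. As in the work of Kenyon and Okounkov on Harnack curves \cite{KO}, we fix the intersection of the curve with an anticanonical divisor, identify deformations with holomorphic differentials, and follow the areas of ovals. Complex orientations were compared with the orientation defined by a meromorphic $2$-form in \cite{O1}.

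\section{Preliminaries}\label{prelim}

\subsection{Real curves}\label{real curves}

A nonsingular \textit{real pseudoholomorphic curve} is an embedded surface in $\CP$, invariant under the complex conjugation $\conj$, which is holomorphic for some tame almost complex structure anti-invariant under $\conj$. Its degree is its class in $H_2(\CP;\Z)=\Z$.

Every embedded symplectic surface invariant under $\conj$ and $s$ is such a curve, for an almost complex structure which is moreover $s$-invariant. Indeed, choose an invariant metric for which the tangent planes of the surface are orthogonal to their symplectic complements, and apply the polar decomposition to the symplectic form.

A nonsingular real curve $C$ is \textit{dividing} if $C\setminus\R C$ has two components $C_+$ and $C_-$, called its \textit{halves}. We always orient $\R C$ as the boundary of $C_+$. A nonsingular real cubic $E$ has a pseudo-line $J$ and at most one oval $O$. It is dividing exactly when it has an oval.

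\subsection{Complex orientations}

Let $\Gamma$ be a union of oriented closed curves in $\RP$. The cycle $2\Gamma$ bounds a unique $2$-chain, and we denote by $\ind_\Gamma(x)$ half the multiplicity of this chain at $x\notin\Gamma$. This \textit{index} depends on a local orientation at $x$, but the product of two indices at $x$ does not. If $\Gamma$ is embedded, put
$$\Phi(\Gamma)=\sum_R \ind_\Gamma(R)^2\chi(R),$$
where $R$ runs over the components of $\RP\setminus\Gamma$. We write $\ind_C$ for $\ind_{\R C}$.

\begin{prop}[Orientation formula; see \cite{Rok}, \cite{Zv}, \cite{V2}]\label{rokhlin}
Let $C$ be a nonsingular dividing algebraic curve of degree $d$. Then $\Phi(\R C)=d^2/4$.

Let $X$ be a second such curve, of degree $e$ and transverse to $C$. Let $\Gamma$ be obtained by smoothing the crossings of $\R C\cup\R X$ according to the orientations. Then
$$\Phi(\Gamma)=\frac{(d+e)^2}4-2\,\#(C_+\cap X_-).$$
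\end{prop}

The second identity is the Rokhlin--Mishachev formula for the nodal curve $C\cup X$. Its last term counts the non-real nodes at which the two halves $C_+\cup X_+$ and $C_-\cup X_-$ meet.

For a dividing cubic $E$, we have $|\ind_E|=3/2$ inside $O$ and $|\ind_E|=1/2$ outside $O$.

Suppose that $\R C$ is a union of nests lying outside each other. The \textit{core} of a nest is the interior of its innermost oval. A nest of depth $k$ is called \textit{coherent} if $|\ind_C|=k$ on its core. A nest of depth $2$ is called \textit{balanced} if $\ind_C=0$ on its core. Its two ovals are then oriented as the boundary of the annulus between them. We denote by $S_k^I$ the scheme $S_k$, oriented so that nine nests of depth $k$ are coherent and the two other nests are balanced.

\begin{lemma}\label{forced}
Let $k=2$ or $k\ge4$. A dividing algebraic curve of degree $6k$ which realizes $S_k$ realizes $S_k^I$.
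\end{lemma}
\textit{Proof. }Let $m_j$ be the value of $|\ind_C|$ on the $j$-th core. It is at most the depth of the nest, and has the same parity. Proposition \ref{rokhlin} gives $\sum m_j^2=9k^2$. If $k=2$, nine of the $m_j$ are equal to $2$ and two are equal to $0$. If $k\ge4$ and a nest of depth $k$ is not coherent, then $\sum m_j^2\le 8k^2+(k-2)^2+8<9k^2$. So these nine nests are coherent, and the two others are balanced.\findemo

\begin{lemma}\label{linking}
Let $C$ and $X$ be as in Proposition \ref{rokhlin}, and suppose that $\R C$ is a union of nests lying outside each other. In the core of the $j$-th nest, choose a point $x_j\notin\R X$. Suppose that every oval of $X$ lying inside the outermost oval of this nest encloses $x_j$. Then
$$\#(C_+\cap X_-)\le\frac{de}4-\sum_j\ind_C(x_j)\ind_X(x_j).$$
\end{lemma}
\textit{Proof. }We make the ovals of $C$ disjoint from $\R X$ by a smooth isotopy, treating each nest from the inside outwards. If an oval $o$ of the $j$-th nest meets $\R X$, then the arcs of $\R X$ cut its interior into regions, at least two of which are digons. Choose a digon which does not contain $x_j$. It contains no oval of $X$ and none of the ovals already treated, since these would enclose $x_j$. Shrink $o$ across this digon.

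If the two sides of the digon start at the same vertex, the move does not change the oriented smoothing up to isotopy. Otherwise the digon has some index $h\pm1$, and the regions beyond its sides have index $h$. The move then changes the Euler characteristics of the sets of index $h-1$, $h$, $h+1$ by $-1$, $2$, $-1$ respectively. So it decreases $\Phi$ by $2$.

We end with a curve $\Gamma'$, isotopic to $\R C$ and disjoint from $\R X$, such that $\Phi(\Gamma)\ge\Phi(\Gamma'\cup\R X)$. Inside an oval of the $j$-th nest of $\Gamma'$, all regions are annuli except the disk containing $x_j$. Hence
$$\Phi(\Gamma'\cup\R X)=\frac{d^2}4+\frac{e^2}4+2\sum_j\ind_C(x_j)\ind_X(x_j),$$
and the lemma follows from Proposition \ref{rokhlin}.\findemo

\subsection{The type of a curve with eleven nests}

The scheme $S_2$ is extremal for one of Arnold's inequalities \cite{Arn}. The following argument is classical (compare \cite{Rok} and \cite{V1}).

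\begin{prop}\label{typeI}
A nonsingular real algebraic curve $C$ of degree $12$ which realizes $S_2$ is dividing.
\end{prop}
\textit{Proof. }Let $A_1,\dots,A_{11}$ be the annuli bounded by the nests, and let $Y$ be the double covering of $\CP$ branched along $C$. The surface $Y$ is simply connected, and $h^{2,0}(Y)=10$. One lift $\tau$ of $\conj$ has as its fixed set eleven disjoint tori $T_j$, lying over the $A_j$. They satisfy $T_j^2=-\chi(T_j)=0$.

The involution $\tau$ exchanges $H^{2,0}$ and $H^{0,2}$ and reverses the hyperplane class. So the intersection form on the $\tau$-invariant part of $H_2(Y;\R)$ is nondegenerate with positive index $10$. The eleven classes $[T_j]$ span an isotropic subspace of this part, and are therefore linearly dependent. Reducing a primitive integer relation modulo $2$, we get a non-empty set $I$ with $\sum_{j\in I}[T_j]=0$ in $H_2(Y;\Z/2)$.

Consider the Smith exact sequence of the deck involution, with coefficients in $\Z/2$ (see \cite{DK}):
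$$H_3(\CP,C)\longrightarrow H_2(\CP,C)\oplus H_2(C)\longrightarrow H_2(Y).$$
The second map is the sum of the transfer and the inclusion, so it kills $(\sum_{I}[A_j],0)$. The $H_2(C)$-component of the first map is the boundary map, which is injective since $H_3(\CP)=0$. Hence $\sum_I[A_j]=0$, and so $\sum_I[\partial A_j]=0$ in $H_1(C;\Z/2)$. These ovals disconnect $C$.\findemo

\section{Admissible curves}\label{admissible}

All curves in this section are algebraic. We describe a class of singular dividing curves which is stable under the deformations and the limits used in section \ref{algebraic}.

\begin{defi}
An admissible curve is a reduced plane curve $C$ whose irreducible components are all real, together with a partition of $C\setminus\R C$ into two open sets $C_+$ and $C_-=\conj(C_+)$, such that at each point of $\R C$:
\begin{itemize}
\item all local branches of $C$ are real and smooth,
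\item their tangent vectors, oriented as the boundary of $C_+$, lie in an open half-plane.
\end{itemize}
\end{defi}

Branches may be tangent to each other, and non-real singular points may be of any analytic type. In a small disk around a real point of multiplicity $m$, the $m$ points where $\R C$ enters the disk are consecutive on its boundary. So the branches can be replaced by $m$ disjoint parallel arcs, all oriented the same way. A \textit{smoothing} of $\R C$ is obtained by doing this at every real singular point and applying a small isotopy. Its oriented isotopy type is well defined, and its index equals $\ind_C$ away from $\R C$.

\subsection{Deformations}\label{deformations}

Let $K$ be an irreducible component of degree $e$ of an admissible curve $C$. Let $\widehat K$ be obtained by normalizing $K$ at its real singular points only, and let $p$ be the arithmetic genus of $\widehat K$. Separating the branches at these points in a thin neighborhood of $K$, we obtain a complex surface with a real structure. It contains $\widehat K$ as a compact curve, and maps to $\CP$ by a local biholomorphism. Let $\mathcal D$ be the germ of the Douady space of deformations of $\widehat K$ in this surface. We identify its members with their images in $\CP$.

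For a nonsingular real cubic $E$, we denote by $\eta$ a real meromorphic $2$-form on $\CP$ with a simple pole along $E$ and no other pole. It has no zero.

\begin{lemma}\label{deform}
The germ $\mathcal D$ is smooth of dimension $3e+p-1$. Replacing $K$ by a nearby real member of $\mathcal D$ turns $C$ into an admissible curve with the same smoothing, up to a small isotopy.

Suppose that $K$ meets $E$ in $3e$ distinct real points. Then the members of $\mathcal D$ passing through these points form a smooth germ $\mathcal D_E$ defined over $\R$. The contraction $v\mapsto\eta(v,\cdot)$ identifies its tangent space with $H^0(\omega_{\widehat K})$.
\end{lemma}
\textit{Proof. }By adjunction, the normal bundle of $\widehat K$ is $\mathcal N=\omega_{\widehat K}\otimes\mathcal O(3)$. By duality $H^1(\mathcal N)=0$. So $\mathcal D$ is smooth with tangent space $H^0(\mathcal N)$, which has dimension $3e+p-1$.

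Under a small real deformation, each local branch at a real point remains real and smooth and moves slightly. Near such a point, choose a real affine function $\ell$ which increases along all the oriented branches. The two halves are given there by $\pm\im\ell>0$, before and after the deformation. Away from $\RP$ they stay close to two disjoint compact sets. This proves the first part.

Contraction with $\eta$ identifies $\mathcal N(-E)$ with $\omega_{\widehat K}$. So the differential of the map $\mathcal D\to E^{3e}$, given by the intersection points with $E$, has kernel $H^0(\omega_{\widehat K})$ and rank $3e-1$. By Abel's theorem, the image of this map lies in a smooth hypersurface, on which the sum of the points is constant. The map is thus a submersion to this hypersurface, and $\mathcal D_E$ is one of its fibers.\findemo

\begin{lemma}\label{smooth}
Every admissible curve $C$ is a limit of nonsingular dividing curves whose oriented real parts are smoothings of $\R C$.
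\end{lemma}
\textit{Proof. }By Zariski's theorem \cite{Zar}, the irreducible plane curves of degree $e$ and geometric genus at most $p$ which are not nodal form a family of dimension less than $3e+p-1$. The germ $\mathcal D$ is immersed in the space of curves of degree $e$, so a generic real member of $\mathcal D$ is nodal. Deform each component of $C$ in this way, and then move the components by small generic real projective transformations. We obtain a nodal admissible curve.

By Brusotti's theorem \cite{Bru}, its nodes can be smoothed independently. Smooth all of them, the real ones according to the orientations. At a real node this glues together the two half-branches lying in $C_+$. At a non-real node, both branches lie in the same half. So the resulting curve is dividing and has the required orientation.\findemo

\subsection{Limits}

\begin{prop}\label{limit}
Let $C_n$ be nonsingular dividing curves of degree $d$, whose real parts are unions of a fixed number of nests lying outside each other. Suppose that for each $j$, the core of the $j$-th nest of $C_n$ contains an open disk $U_j$ independent of $n$. Suppose also that $C_n$ converges to a reduced curve $C$ whose irreducible components are all real.

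Then, after passing to a subsequence, the halves of $C_n$ make $C$ an admissible curve, and $\R C_n$ is a smoothing of $\R C$.
\end{prop}
\textit{Proof. }Near a non-real point of $C$, the curve $C_n$ is a connected Milnor fiber (a disk if the point is smooth), so it lies in one half of $C_n$. After passing to a subsequence, this defines the partition $C\setminus\R C=C_+\amalg C_-$. The convergence is smooth away from the singular points of $C$. It remains to study a real singular point $q$.

\textit{Step 1: a uniform inequality.} Fix $x_j\in U_j$. Let $\mathcal G$ be a connected open neighborhood of the identity in $PGL_3(\R)$ such that $g^{-1}x_j\in U_j$ for all $g\in\mathcal G$ and all $j$. For $g\in\mathcal G$, the point $x_j$ lies in the $j$-th core of $gC_n$, and $\ind_{gC_n}(x_j)=\ind_{C_n}(x_j)$. An oval of the $i$-th nest of $gC_n$ encloses $x_i$, so it can lie inside the $j$-th nest of $C_n$ only if $i=j$. For generic $g$ the two curves are transverse, and Lemma \ref{linking} and Proposition \ref{rokhlin} give
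$$\#(C_{n,+}\cap gC_{n,-})\le\frac{d^2}4-\sum_j\ind_{C_n}(x_j)^2=0 .$$
In fact $C_{n,+}\cap gC_{n,-}$ is empty for all $g\in\mathcal G$. If $gC_n\ne C_n$, an intersection point would be isolated and would persist for nearby $g$. If $gC_n=C_n$, then $g$ preserves each half, because it preserves the indices at the $x_j$ and these are not all zero.

Work in a real affine chart centered at $q$. There is $\delta>0$, independent of $n$, such that
\begin{equation}\label{star}
|\im z+\im z'|\ge\delta\,|\im z|\qquad\text{for all }z,z'\in C_{n,+}\text{ with }|z|,|z'|<\delta .
\end{equation}
Indeed, if this fails for a small enough $\delta$, some real linear map close to the identity sends $-\im z'$ to $\im z$. Composing it with a small real translation, we get $g\in\mathcal G$ with $g(\overline{z'})=z$, a contradiction.

Inequality (\ref{star}) passes to the limit, so it holds on $C_+$. Letting $z$ and $z'$ approach the real part with $|\im z|=|\im z'|$, we also get
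\begin{equation}\label{starstar}
|w+w'|\ge\delta
\end{equation}
for any two oriented unit tangent vectors $w,w'$ of $\R C_n$ at points within distance $\delta$ of $q$.

\textit{Step 2: the branches at $q$ are real and smooth.} Parametrize a branch by $z(t)=t^\nu a+o(t^\nu)$ with $a\in\mathbb C^2\setminus\{0\}$. If the branch is not real, we may assume, after conjugating it, that $z(t)\in C_+$ for all small $t\ne0$. If it is real, we may assume that $z(t)\in C_+$ for $\im t>0$. In the first case, and in the second case when $\nu\ge2$, we can choose $t,t'$ in this domain with $t'^\nu=-t^\nu$ and $\im(t^\nu a)\ne0$. For small $\rho>0$, the points $z(\rho t)$ and $z(\rho t')$ contradict (\ref{star}).

\textit{Step 3: the tangent vectors lie in a half-plane.} Let $w_1,\dots,w_m$ be the oriented unit tangent vectors of the branches at $q$. Choose a small round disk $D$ centered at $q$, containing no $U_j$, in which the branches meet only at $q$ and have tangent vectors within $\delta/8$ of the $w_i$. No oval of $C_n$ lies in $D$. So for large $n$, the set $\R C_n\cap D$ consists of $m$ disjoint arcs, whose ends are $C^1$-close to those of the branches.

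Let $\Theta$ be the set of unit vectors at distance less than $\delta/3$ from an oriented unit tangent vector of these arcs. It contains the $w_i$, and $\Theta\cap(-\Theta)=\emptyset$ by (\ref{starstar}). Each arc and each branch determines a component of $\Theta$. An arc and a branch with neighboring ends determine the same component.

Suppose that $\Theta$ has two distinct components $\Theta_1$ and $\Theta_2$, which correspond to $m_1\ge1$ and $m_2\ge1$ branches. The determinant does not vanish on $\Theta_1\times\Theta_2$, so the two families of branches have intersection number $\pm m_1m_2$ in $D$. This number depends only on their ends. It is zero for the two corresponding families of arcs, which are disjoint, and we have a contradiction.

So $\Theta$ is an arc without antipodal points, and the $w_i$ lie in an open half-plane. The points where $\R C_n$ enters $D$ are then consecutive, and its $m$ disjoint arcs are parallel.\findemo

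\section{Pseudoholomorphic statements}\label{pseudo}

\subsection{A symmetric pencil of cubics}

Put
$$f_1=(y-z)x^2-(y-2z)(y-3z)(y-4z),\qquad f_2=f_1\circ s,\qquad E_i=\{f_i=0\}.$$

\begin{lemma}\label{pencil}
The cubics $E_1$ and $E_2$ are nonsingular, and have ovals $O_1$ and $O_2$ lying outside each other. They meet in nine distinct real points, which lie on their pseudo-lines $J_1$ and $J_2$ and outside both ovals. Every non-real member of the pencil they span is nonsingular.
\end{lemma}
\textit{Proof. }In the chart $z=1$, the curve $E_1$ has equation $x^2=(y-2)(y-3)(y-4)/(y-1)$. So $O_1$ is a bounded oval in the strip $2\le y\le3$, and $O_2$ lies in the strip $-3\le y\le-2$. The nine base points are
$$(\pm\sqrt{24},\,0),\qquad\left(\pm\tfrac12\sqrt{105},\,\pm\tfrac12\right),\qquad[1:0:0],\qquad[1:\pm1:0].$$
A member of the pencil has the form $x^2l(y,z)=q(y,z)$, and is nonsingular if $lq$ has only simple roots. This is the case for $E_1$ and $E_2$. A common root of $l$ and $q$ can occur only at $y/z\in\{0,\infty,\pm\frac12\}$. A double root of $q$ can occur only at a root of the Wronskian $3y^4-54y^2z^2+208z^4$. All these roots are real, and each of them determines a real member of the pencil.\findemo

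\subsection{Construction}

\begin{prop}\label{construction}
For every $k\ge2$, the scheme $S_k^I$ is realized by a nonsingular symmetric dividing real pseudoholomorphic curve of degree $6k$.
\end{prop}
\textit{Proof. }A half of $E_1$ is an annulus bounded by $O_1$ and $J_1$. Choose on it a smooth real function $\vartheta$, equal to $0$ near $O_1$ and to $\pi$ near $J_1$. Extend $e^{i\vartheta}$ to a smooth function $h:\CP\to\mathbb C$ such that $h\circ\conj=\overline h$ and
$$|h|=1\text{ near }E_1,\qquad h=1\text{ near }O_1,\qquad h=-1\text{ near }J_1 .$$
Take a small $c>0$, and numbers $c=c_1<c_2<\dots<c_k=c^{-1}$ with $c_jc_{k+1-j}=1$. Define smooth sections of $\mathcal O(6)$ by
$$G_1=c^{-1}f_1^2-c\,hf_2^2,\qquad G_k=G_1\circ s,\qquad G_j=c_j^{-1}f_1^2+c_jf_2^2\quad(1<j<k).$$
Near the base points, the last formula holds for all $j$. Moreover $G_j\circ s=G_{k+1-j}$. Let $T_j$ be the zero set of $G_j$, and put $\varphi=f_1/f_2$.

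\textit{Step 1: the surfaces $T_j$.} For small $c$, the set $T_1$ lies near $E_1$ and has equation $\varphi^2=c^2h$. Blow up the nine base points. Then $E_1$ is a regular fiber of $\varphi$, and $T_1$ becomes an unramified double covering of $E_1$ whose sheets are $C^1$-close to $E_1$. Hence $T_1\subset\CP$ is a symplectic surface of degree $6$. It is holomorphic near the base points, where it has nodes, and is smooth elsewhere.

Near $O_1$ its two sheets are $\varphi=\pm c$, and near $J_1$ they are $\varphi=\pm ic$. So its real part consists of the nine base points and of two ovals bounding a thin annulus around $O_1$. The covering is trivial over the annulus $E_1\setminus O_1$, which retracts onto $J_1$. Its two sheets over this annulus are exchanged by $\conj$. They are the two halves of $T_1$, and we let $T_{1,+}$ be the one on which $\varphi=ic$ near $J_1$. Since this half is a copy of $E_1$ cut along $O_1$, the two ovals form a balanced nest.

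The surface $T_k=s(T_1)$ has the same description, with a balanced nest around $O_2$. For $1<j<k$, the surface $T_j$ is the union of the two nonsingular conjugate cubics $\varphi=\pm ic_j$. In all cases, let $T_{j,+}$ be the half on which $\varphi=ic_j$ near the base points. We have $|\varphi|=c_j$ on $T_j$, so the $T_j$ meet each other only at the base points.

\textit{Step 2: perturbation at the base points.} Put $\rho=x^2+y^2+z^2$. For small $\delta>0$, the equation $G_j=\delta\rho^3$ defines a nonsingular symplectic surface $T_j'$. At a base point, $u=f_1\rho^{-3/2}$ and $v=f_2\rho^{-3/2}$ are real holomorphic coordinates, in which $T_j'$ is the conic
$$c_j^{-1}u^2+c_jv^2=\delta .$$
So each base point is replaced by an ellipse, and $T_j'$ is dividing. Its chosen half is locally the half of this conic asymptotic to $u=ic_jv$. Hence the $k$ ellipses around a base point all turn in the same direction.

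For $j\ne l$, the surfaces $T_j'$ and $T_l'$ meet only near the base points. Near each of them they meet transversally, at the four real points given by
$$u^2=\frac{\delta c_jc_l}{c_j+c_l},\qquad v^2=\frac{\delta}{c_j+c_l}.$$
Different pairs $\{j,l\}$ give different points. So the union of the $T_j'$ has only real nodes, and is holomorphic near them.

\textit{Step 3: smoothing the nodes.} Consider the equation
$$\prod_{j=1}^k(G_j-\delta\rho^3)=\delta'\psi\rho^{3k},\qquad 0<\delta'\ll\delta .$$
Here $\psi$ is a smooth real function invariant under $\conj$ and equal to $\pm1$ near each node. The signs are chosen so that the nodes are smoothed according to the orientations. This choice is invariant under $s$, so $\psi$ can be taken $s$-invariant.

The zero set is a connected embedded surface of degree $6k$, invariant under $\conj$ and $s$. It is holomorphic near the former nodes and $C^1$-close to the $T_j'$ elsewhere, so it is symplectic. By section \ref{real curves}, it is a real pseudoholomorphic curve. The smoothing glues the chosen halves to each other, so the curve is dividing.

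The oriented smoothing of $k$ concentric ellipses turning in the same direction is a coherent nest of depth $k$. We thus get nine coherent nests around the base points, and two balanced nests around $O_1$ and $O_2$. They lie outside each other by Lemma \ref{pencil}.\findemo

\section{Algebraic statements}\label{algebraic}

This section is devoted to the following prohibition.

\begin{prop}\label{prohibition}
For $k\ge2$, the scheme $S_k^I$ is not realized by any nonsingular dividing real algebraic curve of degree $d=6k$.
\end{prop}

Suppose that $C^0$ is such a curve. We fix its intersection with a suitable cubic, and minimize the area of the annulus of a balanced nest over a class of admissible curves. We show that the minimum is attained, and then that the area can always be decreased.

\subsection{An auxiliary cubic}

\begin{lemma}\label{cubic}
There is a nonsingular real cubic $E$ which meets each of the $9k$ ovals of the coherent nests of $C^0$ transversally in two points, and has no other common point with $C^0$.
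\end{lemma}
\textit{Proof. }Choose generic points $p_1,\dots,p_9$ in the cores of the coherent nests. The cubic $E$ through them is nonsingular and transverse to $C^0$. An oval which meets $\R E$ meets it at least twice. By the Bezout theorem, it is therefore enough to show that each of the $9k$ ovals meets $\R E$.

Suppose that an oval of the ninth nest does not. Then the component of $\R E$ through $p_9$ is an oval $O$ lying inside it, and $p_1,\dots,p_8$ lie on the pseudo-line $J$. Take $x_9$ near $p_9$ and inside $O$, and choose the half of $E$ so that $\ind_{C^0}(x_9)\ind_E(x_9)=3k/2$. For $j\le8$, the index $\ind_E$ takes both values $\pm1/2$ near $p_j$. So we can take $x_j$ near $p_j$ with $\ind_{C^0}(x_j)\ind_E(x_j)=k/2$. The balanced nests contribute $0$. Lemma \ref{linking} now gives
$$0\le\frac{18k}4-8\cdot\frac k2-\frac{3k}2=-k,$$
a contradiction.\findemo

Fix such a cubic $E$. Let $\mathcal P=C^0\cap E$, a set of $3d$ real points. The form $\eta$ of section \ref{deformations} defines an orientation and an area on $\RP\setminus\R E$. From now on, all indices and areas are computed with $\eta$. Note that this orientation is reversed across $\R E$.

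We choose the closed annulus $A^0$ of one balanced nest and the closed core $\Delta^0$ of the other, so that \textit{both are disjoint from $\R E$}. This is possible because $\R E$ does not meet the ovals of these nests and has at most one oval $O$. If $O$ lies in the annulus of a balanced nest, take for $A^0$ the other annulus. If $O$ lies in the core of a balanced nest, take for $A^0$ the annulus of that nest. Otherwise either choice will do. Finally, we choose the half $C^0_+$ so that $\ind_{C^0}=1$ inside $A^0$.

\subsection{An extremal problem}

Let $\mathcal A$ be the set of real curves of degree $d$ which pass through $\mathcal P$ and do not contain $E$. By the Bezout theorem, such a curve meets $E$ only at $\mathcal P$, and is smooth and transverse to $E$ there. Each of its irreducible components meets $E$. Hence the curve is reduced, and all its components are real.

\begin{defi}
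Let $\mathcal Z$ be the set of admissible curves $C\in\mathcal A$ with the following properties.
\begin{itemize}
\item[(Z1)] The smoothing of $\R C$ realizes $S_k^I$, and each oval of its coherent nests meets $\R E$.
\item[(Z2)] The closed annulus $A$ of one balanced nest and the closed core $\Delta$ of the other are bounded by three ovals of $\R C$ containing no singular point of $C$. The annulus $A$ is contained in $A^0$ and is not contractible in it, and $\ind_C=1$ inside $A$. The disk $\Delta$ is disjoint from $\R E$, and $\area\Delta=\area\Delta^0$.
\item[(Z3)] Let $\iota_C$ be the index of the cycle obtained from $\R C$ by deleting these three ovals. Then $\iota_C\ge\iota_{C^0}$ outside $\R C\cup\R C^0\cup\R E$.
\end{itemize}
\end{defi}

The curve $C^0$ belongs to $\mathcal Z$. Note that $\iota_C=\ind_C$ outside $A\cup\Delta$, and that $\iota_{C^0}=0$ in a neighborhood of $A^0$.

\begin{lemma}\label{escape}
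A limit of curves of $\mathcal Z$ does not contain $E$, and so belongs to $\mathcal A$.
\end{lemma}
\textit{Proof. }Suppose that $C_n\in\mathcal Z$ converges to the divisor $aE+C'$, where $a\ge1$ and $E\not\subset C'$.

Take a small holomorphic disk transverse to $E$ at a point of $E\setminus(\R E\cup C')$. For large $n$, it meets $C_n$ in $a$ points, counted with multiplicity. The number of those lying in $C_{n,+}$ does not change when the disk moves along a fixed path in $E\setminus(\R E\cup C')$, provided $n$ is large. After passing to a subsequence, this number depends only on the component of $E\setminus\R E$.

Orient $\R E$ by the residue of $\eta$, which is a real holomorphic $1$-form on $E$ without zeros. For a component $L$ of $\R E$, let $\gamma(L)$ be the above number on the left of $L$ in $E$, minus the number on its right. If $E$ has no oval, then $E\setminus\R E$ is connected and $\gamma(J)=0$. If $E$ has an oval, the Stokes formula shows that each half of $E$ lies on the left of one of $J$, $O$ and on the right of the other. In both cases,
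\begin{equation}\label{sum}
\sum_L\gamma(L)=0 .
\end{equation}

Let $x\in L\setminus C'$. Choose real holomorphic coordinates $(u,v)$ centered at $x$ such that $E=\{v=0\}$ and $\eta=du\wedge dv/v$. We normalize the residue to be $du$. Take a small bidisk $\{|u|\le r,\ |v|\le r'\}$ disjoint from $C'$ and from $A^0$, and let $R$ be its real rectangle. In this bidisk, $C_n$ is an $a$-sheeted branched covering of the $u$-disk, on which $v$ tends uniformly to $0$.

The half $C_{n,+}$ has $\gamma(L)$ more sheets over $\im u>0$ than over $\im u<0$. So its boundary $\R C_n\cap R$ projects to the $u$-axis with degree $\gamma(L)$. For large $n$, the index $\ind_{C_n}$ takes constant values $t_n$ and $b_n$ on the top and bottom sides of $R$. Since the orientation is reversed across $\R E$, we get
$$t_n+b_n=\gamma(L).$$
For large $n$, the disk $\Delta_n$ of (Z2) meets neither of these sides. Otherwise it would contain one of the rectangles $\{|u|\le r,\ \varepsilon\le\pm v\le r'\}$ with $\varepsilon$ arbitrarily small, whereas its area is fixed. Hence $t_n$ and $b_n$ are values of $\iota_{C_n}$, and (Z3) applies to them.

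If $x\notin\mathcal P$, take $R$ disjoint from $\R C^0$. Then $\iota_{C^0}$ takes opposite values on the top and bottom sides, and (Z3) gives $\gamma(L)\ge0$. This holds for every component $L$.

If $x\in\mathcal P$, take $R$ so that $\R C^0$ crosses it in a single arc from the bottom to the top. Then $\iota_{C^0}$ takes two values $m$ and $m+1$ on the top side, and the values $-m$ and $-m-1$ on the bottom side. So (Z3) gives $\gamma(L)\ge(m+1)-m=1$.

Since $\deg C'<d$, the curve $C'$ misses some point of $\mathcal P$. So the second case does occur, and this contradicts (\ref{sum}).\findemo

\begin{lemma}\label{minimum}
The area of $A$ attains its minimum on $\mathcal Z$.
\end{lemma}
\textit{Proof. }Let $C_n\in\mathcal Z$ be a minimizing sequence. We pass to subsequences without further mention. By Lemma \ref{escape}, $C_n$ converges to a curve $C\in\mathcal A$.

By Lemma \ref{smooth}, we can approximate $C_n$ by a nonsingular dividing curve $C_n'$ realizing $S_k^I$. It need not belong to $\mathcal A$. Let $A_n'$, $\Delta_n'$ and $\iota_n'$ be the corresponding annulus, disk and index. We take the approximations so close that the following hold:
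\begin{itemize}
\item $C_n'$ converges to $C$, and each oval of its coherent nests meets $\R E$,
\item $A_n'$ and $\Delta_n'$ are disjoint from $\R E$, and their boundaries and areas are within $1/n$ of those of $A_n$ and $\Delta_n$,
\item $\iota_n'=\iota_{C_n}$ at distance more than $1/n$ from $\R C_n$.
\end{itemize}

\textit{Step 1: the curve $C$ is admissible.} We check that each core of $C_n'$ contains a fixed open disk. In a fixed tubular neighborhood of $\R E$, the curve $\R C_n'$ consists of $3d$ arcs crossing $\R E$. They converge smoothly to the arcs of $\R C$ through $\mathcal P$. The innermost oval of a coherent nest contains one of these arcs, so its core contains a fixed open disk on one side of the arc.

The core surrounded by $A_n'$ contains a fixed open disk of the core surrounded by $A^0$. Finally, $\Delta_n'$ avoids the tubular neighborhood, its area is bounded from below, and its boundary approaches the set $\R C$, which has measure zero. So $\Delta_n'$ also contains a fixed open disk.

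By Proposition \ref{limit}, the curve $C$ is admissible and $\R C_n'$ is a smoothing of $\R C$. In particular $C$ satisfies (Z1).

\textit{Step 2: the three ovals avoid the singular points.} Let $q$ be a real singular point of $C$. It is not on $E$. In a small disk $D$ around $q$, the curve $\R C_n'$ consists of at least two parallel arcs oriented the same way. So the two sides of a strip between consecutive arcs are not both oriented as the boundary of the strip. On the other hand, the annulus and the core of a balanced nest can be oriented so as to induce the given orientation on their whole boundary. Hence no strip lies in such an annulus or core.

It follows that the inner ovals of the balanced nests do not meet $D$. Suppose that the outer oval of $A_n'$ meets $D$. Then $q\in A^0$, and we may assume that $\iota_{C^0}=0$ on $D$. Starting from $A_n'$ and crossing two consecutive arcs, we see the values $1$, $0$, $-1$ of $\ind_{C_n'}$. The third region contains a fixed point $x\in\partial D\setminus(\R C\cup\R C^0)$. This point is neither in $A_n'$ nor in $\Delta_n'$, where the index is $1$ and $0$ respectively. So $\iota_{C_n}(x)=\iota_n'(x)=-1$ for large $n$, which contradicts (Z3).

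Therefore $\partial A_n'$ and $\partial\Delta_n'$ converge smoothly to three ovals of $\R C$ without singular points. Conditions (Z2) and (Z3) pass to the limit, and so does the area of the annulus.\findemo

\subsection{Shrinking the annulus}

\begin{lemma}\label{shrink}
For every $C\in\mathcal Z$, there is a curve in $\mathcal Z$ whose annulus $A$ has smaller area.
\end{lemma}
\textit{Proof. }Let $K$ be the irreducible component of $C$ containing the inner oval of $A$. Its normalization $\widetilde K$ is a dividing curve. Let $\widetilde K_+$ be its closed half corresponding to $C_+$. A boundary circle of $\widetilde K_+$ is either a component of $\partial A$, or the circle $\partial\Delta$, or neither. In the last case we call it \textit{ordinary}. There is at least one ordinary circle, because $K$ passes through a point of $\mathcal P$.

For $\lambda\in[0,1]$, let $H_\lambda$ be the harmonic function on $\widetilde K_+$ with boundary values
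$$0\text{ on the ordinary circles},\qquad 1\text{ on the components of }\partial A,\qquad\lambda\text{ on }\partial\Delta .$$
It is not constant, and takes its values in $[0,1]$. The holomorphic form $\omega_\lambda=2i\,\partial H_\lambda$ is real along the boundary. By reflection, it extends to a real holomorphic form on $\widetilde K$, and so defines a real section of $\omega_{\widehat K}$. Its value on an oriented unit tangent vector of the boundary is the inward normal derivative of $H_\lambda$. By the Hopf lemma, $\omega_\lambda$ is strictly positive on the circles where $H_\lambda=0$, and strictly negative on those where $H_\lambda=1$.

By Lemma \ref{deform}, each $\omega_\lambda$ is a tangent vector to the real part of $\mathcal D_E$. If $\partial\Delta\not\subset K$, choose a real path $K_t$ in $\mathcal D_E$ with $K_0=K$ and initial velocity $\omega_0$.

If $\partial\Delta\subset K$, the derivative of $\area\Delta$ in the direction $\omega_\lambda$ is $\pm\int_{\partial\Delta}\omega_\lambda$. This integral is positive for $\lambda=0$ and negative for $\lambda=1$. So the condition $\area\Delta=\area\Delta^0$ defines a smooth hypersurface in the real part of $\mathcal D_E$, and some $\omega_\lambda$ is tangent to it. In this case, choose the path $K_t$ in this hypersurface, with initial velocity $\omega_\lambda$.

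Let $C_t$ be obtained from $C$ by replacing $K$ with $K_t$. For small $t>0$, it belongs to $\mathcal A$. By Lemma \ref{deform}, it is admissible and satisfies (Z1).

Let $v_t$ be the velocity of the real circles of $K_t$. By continuity, for small $t$ the form $\eta(v_t,\cdot)$ remains positive along the ordinary circles, and negative along the components of $\partial A$ which move. The latter therefore move into $A$. So (Z2) still holds, and the area of $A$ strictly decreases. The difference $\iota_{C_t}-\iota_C$ is the multiplicity of the $2$-chain swept out by the ordinary circles. Outside $\R E$ this chain is positively oriented by $\eta$, so $\iota_{C_t}\ge\iota_C$. Hence (Z3) holds, and $C_t\in\mathcal Z$.\findemo

\textit{Proof of Proposition \ref{prohibition}. }If $C^0$ exists, the set $\mathcal Z$ is not empty, and Lemmas \ref{minimum} and \ref{shrink} contradict each other.\findemo

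\small
\begin{thebibliography}{OS2}
\addcontentsline{toc}{section}{References}

\bibitem[Arn]{Arn} V. I. Arnold, On the arrangement of ovals of real plane algebraic curves, involutions of four-dimensional smooth manifolds, and the arithmetic of integral quadratic forms, \textit{Funct. Anal. Appl.} 5 (1971).

\bibitem[Br]{Br} E. Brugall\'e, Symmetric plane curves of degree 7: pseudoholomorphic and algebraic classifications, \textit{J. Reine Angew. Math.} 612 (2007); arXiv:math/0404030.

\bibitem[Bru]{Bru} L. Brusotti, Sulla ``piccola variazione'' di una curva piana algebrica reale, \textit{Rend. Accad. Lincei} (5) 30 (1921).

\bibitem[DK]{DK} A. Degtyarev and V. Kharlamov, Topological properties of real algebraic varieties: du c\^ot\'e de chez Rokhlin, \textit{Russian Math. Surveys} 55:4 (2000).

\bibitem[FO]{FO} S. Fiedler-Le Touz\'e and S. Yu. Orevkov, A flexible affine $M$-sextic which is algebraically unrealizable, \textit{J. Algebraic Geom.} 11 (2002), 293--310. Corrigendum, with E. Shustin: arXiv:1801.04905.

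\bibitem[FS]{FS} R. Fintushel and R. Stern, Symplectic surfaces in a given homology class, \textit{J. Differential Geom.} 52 (1999).

\bibitem[Gro]{Gro} M. Gromov, Pseudo holomorphic curves in symplectic manifolds, \textit{Invent. Math.} 82 (1985), 307--347.

\bibitem[KO]{KO} R. Kenyon and A. Okounkov, Planar dimers and Harnack curves, \textit{Duke Math. J.} 131 (2006).

\bibitem[O1]{O1} S. Yu. Orevkov, Algebraically unrealizable complex orientations of plane real pseudoholomorphic curves, \textit{Geom. Funct. Anal.} 31 (2021), 930--947.

\bibitem[O2]{O2} S. Yu. Orevkov, On arrangements of plane real quartics with respect to three lines, arXiv:2607.19457.

\bibitem[OS1]{OS1} S. Yu. Orevkov and E. I. Shustin, Flexible, algebraically unrealizable curves: rehabilitation of Hilbert--Rohn--Gudkov approach, \textit{J. Reine Angew. Math.} 551 (2002), 145--172.

\bibitem[OS2]{OS2} S. Yu. Orevkov and E. I. Shustin, Pseudoholomorphic algebraically unrealizable curves, \textit{Mosc. Math. J.} 3 (2003), 1053--1083.

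\bibitem[Rok]{Rok} V. A. Rokhlin, Complex topological characteristics of real algebraic curves, \textit{Russian Math. Surveys} 33:5 (1978), 85--98.

\bibitem[V1]{V1} O. Ya. Viro, Progress in the topology of real algebraic varieties over the last six years, \textit{Russian Math. Surveys} 41:3 (1986), 55--82.

\bibitem[V2]{V2} O. Ya. Viro, Generic immersions of the circle to surfaces and the complex topology of real algebraic curves, \textit{Amer. Math. Soc. Transl.} (2) 173 (1996).

\bibitem[W]{W} J.-Y. Welschinger, Courbes alg\'ebriques r\'eelles et courbes flexibles sur les surfaces r\'egl\'ees de base $\mathbb CP^1$, \textit{Proc. London Math. Soc.} 85 (2002).

\bibitem[Zar]{Zar} O. Zariski, Dimension-theoretic characterization of maximal irreducible algebraic systems of plane nodal curves of a given order $n$ and with a given number $d$ of nodes, \textit{Amer. J. Math.} 104 (1982).

\bibitem[Zv]{Zv} V. I. Zvonilov, Complex orientations of real algebraic curves with singularities, \textit{Soviet Math. Dokl.} 27 (1983).

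\end{thebibliography}
\end{document}
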